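\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{assumA}{Assumption A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{Complete Convergence for Voter Model Perturbations\\ with a Dominant Stable Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cox, Durrett and Perkins attached a reaction function $f$ to each perturbation of the voter model on $\Z^d$, $d\ge3$, and used it to give conditions for coexistence and for extinction. We show that if $\int_0^u f$ has a unique maximizer $\rho$ in $[0,1]$ and $f'(\rho)<0$, then small perturbations obey a complete convergence theorem. Besides the traps there is at most one extremal stationary distribution. It is close to the voter equilibrium of density $\rho$, and its correlations decay exponentially in space and time. The process need not be symmetric, cancellative, attractive or of finite range. In dimensions $d\ge 3$ this proves two conjectures of Cox and Perkins, one on the asymmetric Lotka-Volterra model and one on the $q$-voter model with an arbitrary neighborhood. It also removes the finite range and convergence rate hypotheses from the extinction theorem of Cox, Durrett and Perkins. The main tool is a representation of the gradient of the semigroup by a signed random walk that moves through the particle system.
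\end{abstract}

{\footnotesize\noindent AMS {\it subject classifications}. Primary 60K35. Secondary 35K57, 82C22, 92D25.}

\section{Introduction and Statement of Results}

We work with the voter model perturbations of Cox, Durrett and Perkins \cite{CDP}, whose results are cited by their numbers in the 2011 arXiv version. Fix $d\ge3$ and let $|x|$ be the supremum norm. Let $p$ be a symmetric irreducible probability kernel on $\Z^d$ with $p(0)=0$ and covariance matrix $\sigma^2I$, and let $(Y^1,\dots,Y^{N_0})$ be a random vector of points of $\Z^d$. Both $p$ and the $Y^i$ are assumed to have exponential tails. For $\xi\in\{0,1\}^{\Z^d}$ put $f_i(x,\xi)=\sum_yp(y-x)1\{\xi(y)=i\}$. A {\it voter model perturbation} is a family of spin-flip systems $\xi_t$, indexed by small $\vep>0$, in which a site $x$ in state $1-i$ changes to $i$ at rate
\begin{equation}\label{rates}
c_\vep(x,\xi)=(\vep^{-2}-\vep_1^{-2})f_i(x,\xi)+E\,g_i^\vep\bigl(\xi(x+Y^1),\dots,\xi(x+Y^{N_0})\bigr).
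\end{equation}
Here $\vep_1\in(0,\infty]$ is a constant, and the functions $g_i^\vep:\{0,1\}^{N_0}\to[0,\infty)$ converge to limits $g_i$ as $\vep\to0$. These are the standing assumptions of \cite{CDP}, with the sites labelled by $\Z^d$ in place of $\vep\Z^d$. By Proposition 1.1 there, they cover all convergent translation invariant finite range perturbations of a finite range voter model, of either sign.

The only possible traps are the constant configurations $\zero$ and $\one$. Let $\beta_0(\xi)$ and $\beta_1(\xi)$ be the probabilities of absorption in them when $\xi_0=\xi$, with $\beta_i=0$ if the configuration in question is not a trap. Put $\beta_\infty=1-\beta_0-\beta_1$. Since the rates are bounded, $\beta_{1-i}(\xi)=0$ when $\xi$ has infinitely many $i$'s. We say that {\it complete convergence} holds if there is a stationary distribution $\nu$ such that, for every initial state $\xi$,
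\begin{equation}\label{cct}
\xi_t\Rightarrow\beta_0(\xi)\delta_\zero+\beta_1(\xi)\delta_\one+\beta_\infty(\xi)\nu\qquad\text{as }t\to\infty.
\end{equation}
Every stationary distribution is then a mixture of $\nu$ and point masses at traps. Complete convergence holds {\it with coexistence} if, in addition, $\nu$-almost every configuration has infinitely many sites of each type, and $\beta_\infty(\xi)>0$ for all nonconstant $\xi$. The {\it $i$'s take over} if, from any state with infinitely many $i$'s, each site is almost surely in state $i$ at all large times.

The coexistence theorem of \cite{CDP} produces a stationary distribution and locates its density. It leaves open whether there are others and whether the process converges. Theorems \ref{main} and \ref{ext} in Section \ref{general} answer both questions for a generic reaction function. We lead up to them through the limiting PDE and three families of examples.

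\subsection{Hydrodynamic limit}

Let $\mu_u$ be the extremal equilibrium of the voter model with density $u$, and write $\langle F\rangle_u=\int F\,d\mu_u$. Define
\[
D^\vep(\xi)=E\bigl[(1-\xi(0))g_1^\vep(\xi(Y^1),\dots,\xi(Y^{N_0}))-\xi(0)g_0^\vep(\xi(Y^1),\dots,\xi(Y^{N_0}))\bigr],
\]
and define $D$ in the same way from the $g_i$. The {\it reaction function} is $f(u)=\langle D\rangle_u$. It is a polynomial of degree at most $N_0+1$, with $f(0)\ge0\ge f(1)$. By Theorems 1.2 and 1.3 of \cite{CDP}, the density of $1$'s near the site $x/\vep$ is governed, as $\vep\to0$, by
\begin{equation}\label{pde}
\frac{\partial u}{\partial t}=\frac{\sigma^2}{2}\Delta u+f(u).
\end{equation}
All solutions of \eqref{pde} considered below take values in $[0,1]$.

\subsection{PDE results}

Our hypothesis is that some density is linearly stable and spreads from a large enough region.

\begin{assumA}
There are $\rho\in[0,1]$ and $\eta_0,L_0>0$ such that $f(\rho)=0$, $f'(\rho)<0$, and every solution of \eqref{pde} whose initial condition is continuous and within $\eta_0$ of $\rho$ on $[-L_0,L_0]^d$ converges to $\rho$ locally uniformly as $t\to\infty$.
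\end{assumA}

There is a simple way to check this.

\begin{prop}\label{potential}
Suppose $\Phi(u)=\int_0^uf(v)\,dv$ attains its maximum over $[0,1]$ at a single point $\rho$, and $f'(\rho)<0$. Then Assumption A holds.
\end{prop}

Results of this kind are known; see Aronson and Weinberger \cite{AW} and Du and Pol\'a\v cik \cite{DP}. A short proof by the method of \cite{AW} is included in Section \ref{pdeproof}. Two of our examples have
\begin{equation}\label{cubic}
f(u)=u(1-u)[(1-u)A_0+uA_1],\qquad \Phi(1)=(A_0+A_1)/12 .
\end{equation}
For such $f$ the proposition applies with $\rho=A_0/(A_0-A_1)$ if $A_0>0>A_1$, with $\rho=0$ if $A_0<0$ and $A_0+A_1<0$, and with $\rho=1$ if $A_1>0$ and $A_0+A_1>0$.

\subsection{Lotka-Volterra systems}

In the model $LV(\alpha_0,\alpha_1)$ of Neuhauser and Pacala \cite{NP}, a site in state $1-i$ changes to $i$ at rate $f_i+(\alpha_{1-i}-1)f_i^2$. Start coalescing $p$-walks from $0$ and from two independent sites with law $p$. Let $p_2$ be the probability that the last two coalesce and never meet the first, let $p_3$ be the probability that no two of them meet, and put $m_0=p_2/(p_2+p_3)\in(0,1)$. The complement of three rays in the plane is the union of the open sectors
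\begin{gather*}
S_*=\{\theta_0/m_0<\theta_1<m_0\theta_0\},\\
S_0=\{\theta_1>\max(\theta_0,m_0\theta_0)\},\qquad S_1=\{\theta_0>\max(\theta_1,m_0\theta_1)\}.
\end{gather*}

\begin{thm}\label{lv}
Let $\Theta$ be a compact set of unit vectors in $S_*\cup S_0\cup S_1$. There is an $r_0>0$ such that the following hold for $(\alpha_0,\alpha_1)=(1,1)+r\theta$ with $\theta\in\Theta$ and $0<r<r_0$.

(i) If $\theta\in S_*$, then complete convergence holds with coexistence.

(ii) If $\theta\in S_i$, $i=0,1$, then the $i$'s take over.
\end{thm}

Cox and Perkins \cite{CP14} proved (i) on the diagonal $\alpha_0=\alpha_1$. Their Conjecture 1 asserts it throughout the coexistence region found in \cite{CDP}, and (i) confirms this. Part (ii) is Theorem 1.9 of \cite{CDP} without the assumption that $p$ has finite support.

\subsection{Evolution of cooperation}

Call a finite set $\cN\subset\Z^d$ a {\it neighborhood} if the uniform law on $\cN$ satisfies our assumptions on $p$. In the death-birth dynamics of Ohtsuki, Hauert, Lieberman and Nowak \cite{OHLN}, each site plays a two-strategy game against its neighbors and has fitness $1-w+w\cdot(\text{total payoff})$. At rate one it copies a neighbor chosen with probability proportional to fitness. With $w=\vep^2$ and time sped up by $\vep^{-2}$, this is a voter model perturbation. Its reaction function has the form \eqref{cubic}, where $A_0$ and $A_1$ are linear functions of the payoffs computed in Lemma 1.10 of \cite{CDP}. Durrett \cite{D14} worked out the phase diagram, in which $A_0>0>A_1$ is the region of coexistence. The rates depend on second neighbors and need not be attractive.

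\begin{thm}\label{games}
If $A_0>0>A_1$, then complete convergence holds with coexistence for all small $w>0$.
\end{thm}

\subsection{Nonlinear voter models}

In the {\it $q$-voter model}, $p$ is uniform on a neighborhood $\cN$ and a site changes to $i$ at rate $f_i^q$. Cox and Perkins \cite{CP23} proved complete convergence with coexistence for $q<1$ near $1$ when $|\cN|\le8$, which forces $d\le4$. They conjectured the same for every neighborhood in every dimension $d\ge2$. The next result settles the case $d\ge3$.

\begin{thm}\label{qv}
For every $d\ge3$ and every neighborhood there is a $q_c<1$ such that, for $q_c<q<1$, complete convergence holds with coexistence. The limit $\nu$ is invariant under translations and under the interchange of $0$ and $1$.
\end{thm}

In the nonlinear voter model of \cite[Section 1.5]{CDP}, a site samples four other sites within a given range. Its perturbing flip rate is $a(j)$ if $j$ of them disagree with it, where $a(0)=0$. Let $b_1=4a(1)-a(4)$ and $b_2=6a(2)-4a(3)$. The following covers Cases 1 and 4A of that paper. In Case 4A the densities $0$ and $1$ are both locally stable.

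\begin{thm}\label{nlv}
Suppose $3b_1+b_2>0$ and $5b_1+b_2>0$. If the range is large enough, then complete convergence holds with coexistence for all small $\vep$.
\end{thm}

\subsection{General Convergence and Extinction Results}\label{general}

Let $P_t$ be the semigroup of $\xi_t$. A function of the configuration is {\it local} if it depends on finitely many coordinates. We write $F_x(\xi)=F(\xi(x+\cdot))$ for the translates of $F$.

\begin{thm}\label{main}
Suppose Assumption A holds and $0<\lambda<|f'(\rho)|$. For all small $\vep$ there is a translation invariant stationary distribution $\nu_\vep$ with the following properties.

(a) Complete convergence \eqref{cct} holds with $\nu=\nu_\vep$. If $0<\rho<1$, it holds with coexistence.

(b) $\nu_\vep\Rightarrow\mu_\rho$ as $\vep\to0$.

(c) There is a $c>0$, independent of $\vep$, such that for local $F,F'$ and some $C=C(F,F',\vep)$,
\[
\int|P_tF-\nu_\vep(F)|\,d\nu_\vep\le Ce^{-\lambda t},\qquad|\Cov_{\nu_\vep}(F,F'_x)|\le Ce^{-c\vep|x|}.
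\]
\end{thm}

\begin{thm}\label{ext}
Suppose Assumption A holds with $\rho=0$, and $\zero$ is a trap for all small $\vep$. Then for small $\vep$ and any initial state, almost surely either the process is absorbed in $\one$ or every site is eventually $0$. In particular the $0$'s take over.
\end{thm}

Theorem 1.16 of \cite{CDP} shows that the $0$'s take over under $f'(0)<0$ and a PDE hypothesis which together imply Assumption A. It also requires that $p$ and the $Y^i$ have finite range, and that $g_i^\vep\to g_i$ at a polynomial rate. Its authors expected the finite range condition to be unnecessary, and Theorem \ref{ext} removes both conditions.

Theorem 1.15 of \cite{CDP} gives coexistence, and shows that all nontrivial stationary densities lie near an interval $[u_*,u^*]$ determined by the PDE. When that interval is a single point $\rho$ with $f'(\rho)<0$, Assumption A holds and Theorem \ref{main} applies. We do not treat multiple zeros of $f$ at the maximum of $\Phi$, or ties for that maximum. Simulations discussed in \cite[Section 1.5]{CDP} suggest that uniqueness can fail when there is a tie.

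Here is an outline of the proof. We estimate the effect on $P_tF$ of changing one initial spin. Section \ref{construction} writes this effect as an expectation for a {\it marked process}, in which a random walk moves through the particle system and alters the sites it visits. The perturbation contributes weights of both signs, and bounding them by their absolute values would lose the stability of $\rho$. But the fast voter dynamics make the marked process forget a local change, in total variation, long before the next weight appears. The signs therefore cancel and leave a scalar potential. Section \ref{local} shows that the mean of this potential at density $u$ is $f'(u)$. This gives a contraction wherever the density is near $\rho$ (Section \ref{blocks}). A percolation estimate in Section \ref{perc} shows that the mark spends nearly all its time in such regions, outside an event whose probability decays at as large an exponential rate as we like. The two theorems are proved in Sections \ref{stationary} and \ref{extinction}.

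\subsection{Application to the examples}

In all the examples both $\zero$ and $\one$ are traps.

\begin{proof}[Proof of Theorem \ref{lv}]
If the result is false, it fails along sequences $r_n\downarrow0$ and $\theta^n\to\theta\in\Theta$. Take $\vep_1=1$, let $Y^1,Y^2$ be independent with law $p$, and for $\vep^2=r_n$ put
\[
g_i^\vep(s_1,s_2)=1\{s_1=i\}\bigl(1+\theta^n_{1-i}1\{s_2=i\}\bigr)\ge0.
\]
For other $\vep$ use $\theta$ in place of $\theta^n$. Then \eqref{rates} is the Lotka-Volterra rate multiplied by $\vep^{-2}$. By \cite[Section 1.3]{CDP}, $f$ has the form \eqref{cubic} with
\[
A_0=\theta_0p_2-\theta_1(p_2+p_3),\qquad A_1=\theta_0(p_2+p_3)-\theta_1p_2.
\]
The three cases listed after \eqref{cubic} are exactly $\theta\in S_*$, $\theta\in S_0$ and $\theta\in S_1$. Theorem \ref{main}, Theorem \ref{ext}, and the latter with the types interchanged, now give a contradiction for large $n$.
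\end{proof}

\begin{proof}[Proof of Theorem \ref{games}]
Apply Proposition \ref{potential} and Theorem \ref{main} to \eqref{cubic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qv}]
Let $q=1-\vep^2$. Since $\vep^{-2}(s^q-s)\to-s\log s$ for $s\in[0,1]$, speeding up time by $\vep^{-2}$ gives a voter model perturbation. The shape of its reaction function was found by Agarwal, Simper and Durrett \cite{ASD}; we give a direct derivation. Partition $\{0\}\cup\cN$ according to the eventual coalescence of $p$-walks. Let $w_1,\dots,w_n$ be the sizes, divided by $|\cN|$, of the classes that do not contain $0$. Under $\mu_u$ the classes receive independent Bernoulli$(u)$ values. Call these $U_1,\dots,U_n$. Then
\[
f(u)=u(1-u)[\phi(u)-\phi(1-u)],\qquad\phi(u)=-E\sum_{i=1}^nw_i\log\Bigl(w_i+\sum_{j\ne i}w_jU_j\Bigr).
\]
The logarithm is strictly increasing in each $U_j$, $j\neq i$, and $P(n\ge2)>0$ because $d\ge3$. So $\phi'<0$ on $(0,1)$. Hence $f>0$ on $(0,\frac12)$, $f<0$ on $(\frac12,1)$, and $f'(\frac12)=\frac12\phi'(\frac12)<0$. Proposition \ref{potential} and Theorem \ref{main} apply. The symmetry of $\nu$ follows from its uniqueness.
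\end{proof}

\begin{proof}[Proof of Theorem \ref{nlv}]
By \cite[Section 1.5]{CDP}, $f(\frac12)=0$, and as the range tends to infinity the coefficients of $f$ converge to those of
\[
b_1u(1-u)^4+b_2u^2(1-u)^3-b_2u^3(1-u)^2-b_1u^4(1-u).
\]
In terms of $s=u(1-u)\in[0,\frac14]$, the primitive of this polynomial is $b_1s^2/2+(b_2-b_1)s^3/3$. At $s=\frac14$ it has value $(5b_1+b_2)/192>0$ and $s$-derivative $(3b_1+b_2)/16>0$, and it has at most one critical point with $s>0$. So its unique maximum is at $u=\frac12$, where its second derivative in $u$ is negative. These properties pass to $\Phi$ when the range is large. Now apply Proposition \ref{potential} and Theorem \ref{main}.
\end{proof}

\subsection{Comparison with earlier methods}

The complete convergence theorems of \cite{CP14,CP23}, and the uniqueness results of Sturm and Swart \cite{SS}, rest on an annihilating dual. They require cancellative dynamics, which for these models implies symmetry between the types. On the other hand they include cases with $d\le2$, where our method does not apply. Birkner and Depperschmidt \cite{BD} proved complete convergence for a non-monotone population model by combining the stability of a deterministic limit with oriented percolation. We follow the same broad plan, but estimate gradients where they couple two copies of the process.

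Several of our tools are borrowed. The graphical representation, its dual, and the passage from a PDE to a block construction come from Durrett and Neuhauser \cite{DN} and \cite{CDP}. Commuting a gradient with a generator to obtain a Feynman--Kac formula is the idea behind the representation of Helffer and Sj\"ostrand \cite{HS}; Chafa\"\i{} and Joulin \cite{CJ} give a discrete version for birth-death chains. Comparing two configurations one site at a time is the method of Dobrushin and of path coupling \cite{BuD}. The contour estimates are of the kind found in \cite{D84}. What we add is the cancellation of signs, the identification of the resulting potential with $f'$, and the control of the density along the path of the mark.

\section{Construction, Duality and Coupling}\label{construction}

\subsection{Preliminaries}

As in \cite[Section 2.1]{CDP}, we rename $\vep^{-2}-\vep_1^{-2}$ as $\vep^{-2}$, and so assume $\vep_1=\infty$. This changes neither the processes nor $f$. Fix $c^*>0$ with $c^*\ge\|g_0^\vep\|_\infty+\|g_1^\vep\|_\infty$ for all small $\vep$. Put $c_b=c^*(N_0+1)$ and $Y^0=0$. The norm of a signed measure is its total variation norm.

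Let $p_t$ be the semigroup of the rate one $p$-walk, let $p_t^\vep=p_{t/\vep^2}$, and let $H_t$ be the semigroup generated by $\sigma^2\Delta/2$. We use two standard facts. First, two $p$-walks with any starting points can be coupled so that they eventually agree (see \cite[Section II.1]{L}). Consequently, for fixed $y$ and $M$,
\begin{equation}\label{shift}
\lim_{t\to\infty}\sup_{\xi,x}|p_{t-M}\xi(x+y)-p_t\xi(x)|=0.
\end{equation}
Second, for a function $\phi$ on $\Z^d$ define $\bar\phi(x)=\phi(\lfloor x/\vep\rfloor)$, $x\in\R^d$. The local central limit theorem gives, uniformly for $t$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{lclt}
\sup_{\|\phi\|_\infty\le1}\|\overline{p_t^\vep\phi}-H_t\bar\phi\|_\infty\to0\quad\text{and}\quad\max_yp^\vep_t(0,y)=O(\vep^d)\qquad\text{as }\vep\to0.
\end{equation}

\subsection{Construction of $\xi_t$ and its dual}

Each site $x$ carries independent Poisson processes of {\it events}. Voter events occur at rate $\vep^{-2}$. Each has one {\it input}, a site with law $p(\cdot-x)$, whose value is copied to $x$. Reaction events occur at rate $c^*$. Each has inputs $x+Y^0,\dots,x+Y^{N_0}$, for a fresh copy of $Y$, together with a uniform variable. The latter is used to change $x$ from $1-i$ to $i$ with probability $g_i^\vep(\xi(x+Y^1),\dots,\xi(x+Y^{N_0}))/c^*$.

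The {\it dual} $I^{x,t}_s$, $0\le s\le t$, starts from $\{x\}$ and runs backward from time $t$. When one of its sites has an event at time $t-s$, that site is replaced by the inputs of the event. The value $\xi_t(x)$ is determined by the events met by the dual and the values of $\xi_0$ on $I_t^{x,t}$. See \cite[Sections 2.2--2.4]{CDP}.

\begin{lem}\label{dual}
There is a constant $C$ such that for small $\vep$ and $0\le s\le t$:

(a) $\sum_xP(y\in I_s^{x,t})=E|I_s^{0,t}|\le e^{c_bs}$ for every $y$.

(b) The dual from $(x,t)$ reaches a site $y$ with $\vep|y-x|>r$ with probability at most $Ce^{Ct-r}$.

(c) If each $U_x\in[0,1]$ is a function of the events met by the dual from $(x,t)$, and $\sum|a_x|<\infty$, then $\Var(\sum_xa_xU_x)\le C\vep^{-2}e^{Ct}\sum_xa_x^2$.
\end{lem}

\begin{proof}
The dual is dominated by a branching random walk whose particles take $p$-steps at rate $\vep^{-2}$ and, at rate $c^*$, have $N_0$ children displaced by $Y^1,\dots,Y^{N_0}$. With translation invariance this gives (a).

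Let $S$ be a walk from $0$ that takes $p$-steps at rate $\vep^{-2}$, and also takes steps from a fixed law with exponential tails at a fixed rate. As $p$ has mean zero, each coordinate satisfies $E\exp(\pm\vep S_t^i)\le e^{Ct}$. The maximal inequality for the exponential martingale gives
\begin{equation}\label{tail}
P\Bigl(\sup_{s\le t}\vep|S_s|>r\Bigr)\le2d\,e^{Ct-r}.
\end{equation}
The expected number of particles at time $t$ whose ancestral path has moved farther than $r/\vep$ is $e^{c^*N_0t}$ times a probability of this form. This proves (b).

Two duals evolve independently until they share a site. So $|\Cov(U_x,U_y)|$ is at most the probability that independent duals from $x$ and $y$ share a site at some time. If $I$ and $I'$ are independent duals from $0$, it follows that
\[
\sum_y|\Cov(U_x,U_y)|\le E\Bigl|\bigcup_{s\le t}\{v-v':v\in I_s,\ v'\in I'_s\}\Bigr|.
\]
An event met by $I$ at time $s$ adds at most $N_0|I'_s|$ points to this union, and similarly for $I'$. By (a), the right side is at most $1+2N_0(\vep^{-2}+c^*)te^{2c_bt}$. Now (c) follows from $|a_xa_y|\le(a_x^2+a_y^2)/2$.
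\end{proof}

\subsection{The marked process}

A {\it marked state} is a pair $z=(\xi,x)$ with $\xi(x)=0$; the site $x$ is the {\it mark}. For $y\ne x$, let $z^y$ be obtained by moving the mark to $y$, writing $1$ at $x$ and writing $0$ at $y$. Put $z^x=z$.

Let $X$ be a path in $\Z^d$ that starts at $x$, has finitely many jumps in bounded intervals, and is independent of the events. Define $Z_t=(\zeta_t,X_t)$, with $Z_0=z$, as follows. Events at the current position of the mark are ignored. All other events act as they do for $\xi_t$. When $X$ jumps to $y$ at time $t$, we set $Z_t=(Z_{t-})^y$. The values of $\zeta_t$ are computed by working backward, as for $\xi_t$.

Say that the dual from $(y,t)$ {\it touches} $X$ if $X_{t-s}\in I_s^{y,t}$ for some $s\le t$. If it does not, then $\zeta_t(y)=\xi_t(y)$, where $\xi_t$ is the unmarked process with the same events and initial configuration.

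\begin{lem}\label{touch}
Suppose $X$ is deterministic and makes at most $J$ jumps from sites of $\Lambda\subset\Z^d$ during $[0,t]$. Then the expected number of $y$ for which the dual from $(y,t)$ stays in $\Lambda$ and touches $X$ is at most $(1+J+(\vep^{-2}+c_b)t)e^{c_bt}$.
\end{lem}

\begin{proof}
Going backward, the first contact occurs in one of three ways. Either $y=X_t$, or at one of the $J$ jump times the dual contains the site from which $X$ jumps, or the dual meets an event that has the marked site as an input. Events having a given site as an input occur at total rate at most $\vep^{-2}+c_b$. Sum over $y$ using Lemma \ref{dual}(a).
\end{proof}

When $X$ is a $p$-walk of rate $\vep^{-2}$, the process $Z$ is Markov. We write $Q_t$ for its transition kernel and $E_z$ for expectations. A superscript $v$, as in $P_t^v$, $P_z^v$ and $E_z^v$, means that there are no reaction events and that the voter events and the mark both have rate one.

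\subsection{The gradient of the semigroup}

Let $\nabla_xF(\xi)$ be the value of $F$ when $\xi(x)$ is set to $1$, minus its value when $\xi(x)$ is set to $0$. For $z=(\xi,x)$ write $\nabla F(z)=\nabla_xF(\xi)$, and define
\[
b(z,y)=\nabla D_y^\vep(z),\qquad\cB G(z)=\sum_yb(z,y)G(z^y),\qquad V^\vep(z)=\sum_yb(z,y).
\]
Define $V$ like $V^\vep$, using $D$. We have
\begin{equation}\label{kbound}
|b(z,y)|\le k(y-x):=c^*\sum_{i=0}^{N_0}P(Y^i=x-y),\qquad\sum_yk(y)=c_b.
\end{equation}
So $\cB$ is a signed kernel of norm at most $c_b$, and the series
\begin{equation}\label{dyson}
K_t=\sum_{n\ge0}\ \int_{0<s_1<\dots<s_n<t}Q_{s_1}\cB Q_{s_2-s_1}\cB\cdots\cB Q_{t-s_n}\,ds_1\cdots ds_n
\end{equation}
defines a semigroup of signed kernels.

\begin{lem}\label{gradient}
For local $F$, $\nabla P_tF=K_t\nabla F$. In particular $\nabla P_t^vF(z)=E_z^v\nabla F(Z_t)$.
\end{lem}

\begin{proof}
The generator of $\xi_t$ is $\mathcal GF=\sum_yd_y\nabla_yF$, where
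\[
d_y(\xi)=\vep^{-2}\sum_wp(w-y)(\xi(w)-\xi(y))+D_y^\vep(\xi).
\]
Let $z=(\xi,x)$, and let $\xi^+$ be $\xi$ with a $1$ written at $x$. The product rule gives
\[
\nabla\mathcal GF(z)=\sum_{y\ne x}d_y(\xi)\nabla_y\nabla_xF(\xi)+\sum_y\nabla_xd_y(\xi)\,\nabla_yF(\xi^+).
\]
Now $\nabla_yF(\xi^+)=\nabla F(z^y)$ and $\nabla_xd_y(\xi)=\vep^{-2}(p(y-x)-1\{y=x\})+b(z,y)$. Therefore $\nabla\mathcal GF=(\cA+\cB)\nabla F$, where
\[
\cA G(z)=\sum_{y\ne x}d_y(\xi)\nabla_yG(\cdot,x)(\xi)+\vep^{-2}\sum_yp(y-x)[G(z^y)-G(z)]
\]
is the generator of $Z$. This computation is valid whenever $\sum_y\|\nabla_yF\|_\infty<\infty$.

By \cite[Theorem I.3.9]{L}, $\sum_y\|\nabla_yP_sF\|_\infty$ is bounded for $s\le t$, and $\partial_sP_sF=\mathcal GP_sF$. So $G_s=\nabla P_sF$ solves $\partial_sG_s=(\cA+\cB)G_s$. The same bound shows that $\sum_y\|\nabla_yG_s(\cdot,x)\|_\infty$ is bounded in $x$ and $s\le t$, so Dynkin's formula applies to $G_{t-s}(Z_s)$. It gives $G_t=Q_tG_0+\int_0^tQ_s\cB G_{t-s}\,ds$, and iteration yields $G_t=K_tG_0$. For the voter model $\cB=0$.
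\end{proof}

The series has a probabilistic meaning. Under a new law $\bar P_z$, let the mark make additional jumps from $x$ to $y$ at rate $k(y-x)$, including null jumps with $y=x$. Let $W_t$ be $e^{c_bt}$ times the product of the ratios $b(Z_{s-},X_s)/k(X_s-X_{s-})$ over the times $s\le t$ of the additional jumps. Conditioning on these times and comparing with \eqref{dyson}, we find
\begin{equation}\label{fk}
K_tG(z)=\bar E_z[W_tG(Z_t)],\qquad|W_t|\le e^{c_bt}.
\end{equation}
Under $\bar P_z$ the mark is still a random walk independent of the events, and $X-X_0$ satisfies \eqref{tail}.

\subsection{Coupling of two marked processes}

The next lemma is what allows the signs in $\cB$ to cancel.

\begin{lem}\label{merge}
For fixed $t>0$ and $w\in\Z^d$,
\[
\lim_{\vep\to0}\ \sup_{z=(\xi,x)}\|Q_t(z^{x+w},\cdot)-Q_t(z,\cdot)\|=0.
\]
\end{lem}

\begin{proof}
We may take $x=0$. Slow time down so that voter events and jumps of the marks have rate one, and reaction events have rate $\vep^2c^*$. Use the same events for the two processes. Independently of the events, couple the two marks so that they agree from a finite time $s_0$ on. Let $A$ be the finite set of sites they visit up to time $s_0$.

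Let $J_s$ be the set of $1$'s in a voter model that starts from $A$, uses our voter events, and has the sites of $A$ held at $1$ until time $s_0$. Given the marks, $E|J_s|\le|A|(1+s_0)$ for all $s$. After time $s_0$, $|J_s|$ is a nonnegative integer valued martingale whose jump rate is bounded below while it is positive. So $J_s$ is eventually empty. Its extinction time $s_1$ and the integral $\int_0^\infty|J_s|\,ds$ are almost surely finite, and their laws depend on neither $\vep$ nor $\xi$.

The two configurations agree off $J_s$ until some reaction event has an input in $J$. Indeed, before $s_0$ the marks act only on $A$, and after $s_0$ the common mark writes the same values in both configurations. Reaction events with an input in $J_s$ occur at rate at most $\vep^2c_b|J_s|$. Hence the two marked states differ at time $t/\vep^2$ with probability at most
\[
P(s_1>t/\vep^2)+E\Bigl[1\wedge\vep^2c_b\int_0^\infty|J_s|\,ds\Bigr],
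\]
which tends to $0$.
\end{proof}

\section{Local equilibrium and the limiting PDE}\label{local}

\subsection{The configuration seen from the mark}

\begin{lem}\label{loceq}
Let $F$ be local.

(a) $\sup_\xi|P_t^vF(\xi)-\langle F\rangle_{p_t\xi(0)}|\to0$ as $t\to\infty$.

(b) Suppose $t_n\to\infty$, $z_n=(\xi^n,x_n)$, and $p_{t_n}\xi^n(X_{t_n})\to u$ in $P^v_{z_n}$-probability. Then
\[
E^v_{z_n}\sum_y\nabla F_y(Z_{t_n})\to\frac{d}{du}\langle F\rangle_u\qquad\text{and}\qquad E^v_{z_n}V(Z_{t_n})\to f'(u).
\]
\end{lem}

\begin{proof}
We begin with (b). Write $\sum_y\nabla F_y(\xi,x)=h(\xi(x+\cdot))$, where $h$ depends on a finite set $A$ of coordinates and $0\notin A$. Look backward from time $t$, in coordinates centered at $X_t$. The reversed mark $\hat X_r=X_{t-r}-X_t$ is a $p$-walk. The voter duals of the sites of $A$ are coalescing $p$-walks, independent of $\hat X$. Continue all these walks for $r\ge t$. Construct the coalescing system from independent walks $S^y$, $y\in A$, by letting each class follow the walk of its first member.

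The value of $\zeta_t(X_t+y)$ is found as follows. If the dual of $y$ meets $\hat X$ before time $t$, the value is $0$ when the first meeting is caused by a jump of the dual, and $1$ when it is caused by a jump of $\hat X$. Otherwise the value is read from $\xi$ at the endpoint of the dual. Let $\Pi_r$ record the values assigned by meetings up to time $r$, together with the partition of the remaining sites of $A$ into coalesced classes. By transience, $\Pi_r$ equals a limit $\Pi_\infty$ for all large $r$. Let $\Psi(\pi,u)$ be the mean of $h$ when the unassigned classes of $\pi$ receive independent Bernoulli$(u)$ values. We claim that
\begin{equation}\label{seen}
\lim_{t\to\infty}\ \sup_{z=(\xi,x)}\bigl|E_z^vh(\zeta_t(X_t+\cdot))-E_z^v\Psi(\Pi_\infty,p_t\xi(X_t))\bigr|=0.
\end{equation}

Fix $M<t$. Outside an event whose probability tends to $0$ as $M\to\infty$, no two of the independent walks $\hat X$, $S^y$ meet after time $M$. In that case $\Pi_M=\Pi_t=\Pi_\infty$, and an unassigned class with first member $y$ has the value $\xi(X_t+S_t^y)$. Given $\hat X$ and the walks $S^y$ up to time $M$, the variables $\xi(X_t+S_t^y)$ are independent, with means $p_{t-M}\xi(X_t+S_M^y)$. By \eqref{shift}, replacing these means by $p_t\xi(X_t)$ changes the expectation by an amount that tends to $0$ uniformly in $z$. Letting $t\to\infty$ and then $M\to\infty$ proves \eqref{seen}. The same argument with no mark proves (a).

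By \eqref{seen}, the first limit in (b) exists and equals the polynomial $\psi(u)=E\Psi(\Pi_\infty,u)$. To identify $\psi$, let $\pi_u$ be product measure with density $u$. Let $E^v_u$ denote expectation when the mark starts at $0$ and the other sites have law $\pi_u$. Given the events, $F(\xi_t)$ depends on a bounded number of coordinates of $\xi_0$. So we may differentiate in $u$ one coordinate at a time, and Lemma \ref{gradient} and translation invariance give
\[
\frac{d}{du}\int P_t^vF\,d\pi_u=\sum_x\int\nabla_xP_t^vF\,d\pi_u=E_u^v\sum_y\nabla F_y(Z_t).
\]
Here $p_t\xi(X_t)\to u$ in probability, so the right side tends to $\psi(u)$ by \eqref{seen}. The polynomials $\int P_t^vF\,d\pi_u$ have bounded degree and converge to $\langle F\rangle_u$, so their derivatives converge too. This identifies $\psi$.

Finally, $D$ is an average over $Y$ of local functions that are bounded by $c^*$ and depend on at most $N_0+1$ coordinates. The second limit in (b) follows from the first by bounded convergence.
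\end{proof}

A voter dual meets a reaction event within time $r$ with probability at most $c^*r$. So (a) implies that for local $F$ and fixed $r>0$,
\begin{equation}\label{short}
\limsup_{\vep\to0}\ \sup_\xi|P_rF(\xi)-\langle F\rangle_{p_r^\vep\xi(0)}|\le Cr.
\end{equation}
The constant depends on $F$ only through $\|F\|_\infty$ and the number of coordinates involved. Averaging over $Y$ gives the same bound for $|P_rD^\vep(\xi)-f(p_r^\vep\xi(0))|$.

\subsection{A uniform hydrodynamic limit}

We need a form of \cite[Theorem 1.2]{CDP} that is uniform in the initial state. Let $u_\xi$ be the solution of $u(t)=H_t\bar\xi+\int_0^tH_{t-s}f(u(s))\,ds$. It takes values in $[0,1]$, and for $t>0$ it is a classical solution of \eqref{pde}.

\begin{lem}\label{hydro}
As $\vep\to0$, $E_\xi\xi_t(x)-u_\xi(t,\vep x)\to0$ uniformly in $\xi$, in $x$, and in $t$ in compact subsets of $(0,\infty)$.
\end{lem}

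\begin{proof}
Let $u^\vep(t,x)=E_\xi\xi_t(x)$ and $\phi_s(x)=E_\xi D_x^\vep(\xi_s)$. Applying the generator to $\xi(x)$ gives
\begin{equation}\label{mean}
u^\vep(t)=p_t^\vep\xi+\int_0^tp^\vep_{t-s}\phi_s\,ds.
\end{equation}
Fix $0<r<t_0<t_1$, let $s\in[t_0,t_1]$, and put $U=p_r^\vep\xi_{s-r}(x)$. By the Markov property and \eqref{short},
\[
\phi_s(x)=Ef(U)+O(r)+o(1),\qquad u^\vep(s,x)=EU+O(r)+o(1).
\]
By Lemma \ref{dual}(c) and \eqref{lclt}, $\Var U=O(\vep^{d-2})$ for fixed $r$. Letting $\vep\to0$ and then $r\to0$, we see that $\phi_s(x)-f(u^\vep(s,x))\to0$ uniformly in $\xi$, $x$ and $s\in[t_0,t_1]$.

Insert this in \eqref{mean} and use \eqref{lclt}. Then $\bar u^\vep$ satisfies the integral equation for $u_\xi$ up to an error that is bounded on $[0,t_1]$ and tends to $0$ uniformly on $[t_0,t_1]$, for every $t_0>0$. Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{potential}}\label{pdeproof}

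Since $f(0)\ge0\ge f(1)$, we have $f(\rho)=0$ even when $\rho$ is an endpoint. We prove that $\liminf u\ge\rho$ locally uniformly. The upper bound follows by considering $1-u$. We may assume $\rho>0$. If $\alpha<\rho$ is close enough to $\rho$, then $f>0$ on $[\alpha,\rho)$ and $\Phi<\Phi(\alpha)$ on $[0,\alpha)$. Consider
\[
\tfrac12\sigma^2\psi''+2c\psi'+f(\psi)=0,\qquad\psi(0)=\alpha,\quad\psi'(0)=0.
\]
When $c=0$ we have $\psi''(0)<0$ and $\frac14\sigma^2(\psi')^2=\Phi(\alpha)-\Phi(\psi)$. So $\psi$ reaches $0$ at a finite point $r_1$, with $\psi'<0$ on $(0,r_1]$. By continuous dependence the same is true for some $c>0$, which we fix.

Extend $\psi$ by $\alpha$ to the negative axis. Put $r_2=\sigma^2(d-1)/(2c)$ and $w(t,x)=\psi(|x|_2-r_2-ct)$ on the region $|x|_2\le r_1+r_2+ct$, where $|x|_2$ is the Euclidean norm. The function $w$ is $C^1$ with bounded second derivatives, and it vanishes on the lateral boundary. The quantity $\partial_tw-\frac12\sigma^2\Delta w-f(w)$ equals $-f(\alpha)<0$ for $|x|_2<r_2+ct$. In the rest of the region it equals
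\[
\Bigl(c-\frac{\sigma^2(d-1)}{2|x|_2}\Bigr)\psi'\le0.
\]
By the comparison principle, if $u(0,x)\ge\alpha$ for $|x|_2\le r_1+r_2$, then $u(t,x)\ge\alpha$ for $|x|_2\le ct$.

Let $v'=f(v)$ with $v(0)=\alpha$, so that $v(s)\uparrow\rho$. As $f$ is Lipschitz on $[0,1]$, another comparison gives
\[
u(t+s,x)\ge v(s)-e^{Cs}H_s1_{\{|\cdot|_2>ct\}}(x).
\]
Let $t\to\infty$ and then $s\to\infty$. \qed

\section{Good blocks}\label{blocks}

Assumption A is in force from now on. Fix $\lambda<\lambda'<|f'(\rho)|$, put $\iota=(|f'(\rho)|-\lambda')/2$, and fix an integer $L\ge\max(4,L_0+2)$. We choose three constants $\eta,\tau,a$, in this order. None of them depends on $\vep$.

By Lemma \ref{loceq}(b), for every small enough $\eta>0$ the following holds for all large $t$ and all $z=(\xi,x)$:
\begin{equation}\label{eta}
P_z^v(|p_t\xi(X_t)-\rho|>2\eta)\le\eta\quad\text{implies}\quad E_z^vV(Z_t)\le f'(\rho)+\iota.
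\end{equation}
Fix such an $\eta<1$ with $3\eta\le\eta_0$, and with $\eta<\min(\rho,1-\rho)$ if $0<\rho<1$. Next take $\tau\in(0,\eta]$ with
\begin{equation}\label{tau}
c_b\tau\le1,\qquad\tau\max_{[0,1]}|f|\le\eta,\qquad d\sigma^2\tau\le\eta/4,\qquad C_1\tau\le\iota/2,
\end{equation}
where $C_1=C_1(c^*,N_0)$ is the constant in the proof of Lemma \ref{contract}. Finally, partition $\R^d$ into half-open cells of side $a$ with corners in $a\Z^d$, where $1/a$ is an integer. Take $a$ so small that, for all $x$ and all $s\in[\tau^2,\tau]$, averaging the density of $H_s(x,\cdot)$ over each cell changes it by at most $\eta/4$ in $L^1$.

We number the blocks by integers, so that only planar percolation will be needed. There is a bijection $\Gamma:\Z\to\Z^d$ with
\begin{equation}\label{Gamma}
\Gamma(0)=0,\qquad|\Gamma(j+1)-\Gamma(j)|\le6,\qquad|j|\le(2|\Gamma(j)|+1)^d.
\end{equation}
Indeed, the vertices of a finite connected graph can be listed, starting from any one of them, so that consecutive vertices are at distance at most $3$ \cite{K}. Apply this to the shells $\{|x|=n\}$ in turn, starting each next to the end of the previous one. This gives a list $y_0=0,y_1,y_2,\dots$ of $\Z^d$. Put $\Gamma(j)=y_{2j}$ for $j\ge0$ and $\Gamma(j)=y_{-2j-1}$ for $j<0$.

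A {\it cube} is the set of sites $x$ for which $\vep x$ lies in a given cell. {\it Block $j$} is the set of sites with $\vep x\in L\Gamma(j)+[-L,L)^d$. Each cube lies in $2^d$ blocks. A block is {\it good} for $\xi$ if the average of $\xi$ over each of its cubes is within $\eta$ of $\rho$. Let $G(\xi)\subset\Z$ be the set of good blocks. For a site $x$, let $j(x)$ be the index $j$ with $\vep x\in L\Gamma(j)+[-L/2,L/2)^d$.

Suppose $j\in G(\xi)$, $s\in[\tau^2,\tau]$ and $|x-L\Gamma(j)|\le L-1$. By \eqref{tau}, $H_s(x,\cdot)$ gives mass at most $\eta/4$ to the complement of $L\Gamma(j)+[-L,L)^d$. The choice of $a$ then gives $|H_s\bar\xi(x)-\rho|\le3\eta/2+o(1)$. In view of \eqref{lclt}, for small $\vep$ we have
\begin{equation}\label{smooth}
|H_s\bar\xi(x)-\rho|\le2\eta\quad\text{and}\quad|p_s^\vep\xi(\lfloor x/\vep\rfloor)-\rho|\le2\eta.
\end{equation}

\begin{lem}\label{contract}
For small $\vep$, if $z=(\xi,x)$ and $j(x)\in G(\xi)$, then $\|K_\tau(z,\cdot)\|\le e^{-\lambda'\tau}$.
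\end{lem}

\begin{proof}
Below, $o(1)$ refers to $\vep\to0$ and is uniform in $z$. The terms with $n\ge2$ in \eqref{dyson} have total norm at most $c_b^2\tau^2$. For the term with $n=1$, note that for any marked state $z'$,
\[
\cB Q_r(z',\cdot)-V^\vep(z')Q_r(z',\cdot)=\sum_yb(z',y)\bigl[Q_r((z')^y,\cdot)-Q_r(z',\cdot)\bigr].
\]
For each $r>0$ the norm of this measure tends to $0$ uniformly in $z'$, by Lemma \ref{merge} and \eqref{kbound}. It is always at most $2c_b$. Hence $K_\tau(z,\cdot)$ is within $c_b^2\tau^2+o(1)$ in norm of
\[
Q_\tau(z,\cdot)+\int_0^\tau Q_sV^\vep Q_{\tau-s}(z,\cdot)\,ds=E_z\Bigl[1+\int_0^\tau V^\vep(Z_s)\,ds\,;\ Z_\tau\in\cdot\Bigr].
\]
Since $|V^\vep|\le c_b\le1/\tau$, the last measure is {\it nonnegative}, and its norm is its total mass. Thus
\[
\|K_\tau(z,\cdot)\|\le1+\int_0^\tau E_zV^\vep(Z_s)\,ds+c_b^2\tau^2+o(1).
\]

As $\vep\to0$, $V^\vep\to V$ uniformly. Seen from the mark, $V$ is an average over $Y$ of functions that are bounded by $c_b$ and depend on at most $(N_0+1)^2$ sites. Deleting the reaction events changes the value at one of these sites at time $s$ with probability at most $c^*s$. Therefore
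\[
E_zV^\vep(Z_s)\le E_z^vV(Z_{s/\vep^2})+2c_b(N_0+1)^2c^*s+o(1).
\]
Let $s\in[\tau^2,\tau]$. We have $P_z^v(\vep|X_{s/\vep^2}-x|>1)\le d\sigma^2\tau\le\eta$ and $L/2+1\le L-1$. So \eqref{smooth} and \eqref{eta} give $E^v_zV(Z_{s/\vep^2})\le f'(\rho)+\iota=-\lambda'-\iota$. For $s<\tau^2$ we use $|V^\vep|\le c_b$, noting that $|f'(\rho)|\le c_b$ by Lemma \ref{loceq}(b). For a constant $C_1(c^*,N_0)$ we obtain
\[
\|K_\tau(z,\cdot)\|\le1-(\lambda'+\iota)\tau+C_1\tau^2+o(1).
\]
By \eqref{tau} this is at most $1-\lambda'\tau$ for small $\vep$.
\end{proof}

Next we show that good blocks spread, even in the presence of the mark. For $R>L$ let $\Lambda_j=\{x:|\vep x-L\Gamma(j)|\le R\}$.

\begin{lem}\label{block}
There are $R>L$ and an integer multiple $T$ of $\tau$ such that, for every $\delta_0>0$, the following holds for small $\vep$. Let $t\in[T,2T]$, $j'\in G(\xi)$ and $|j-j'|\le1$. Let $X$ be a deterministic path with at most $\vep^{-5/2}$ jumps from sites of $\Lambda_j$ during $[0,t]$, and let $\zeta_0=\xi$. Then $j\in G(\zeta_t)$ on a set of probability at least $1-\delta_0$ that is determined by the events in $\Lambda_j\times[0,t]$. The same is true for the unmarked process.
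\end{lem}

\begin{proof}
By \eqref{smooth} and \eqref{tau}, $|u_\xi(\tau,x)-\rho|\le3\eta\le\eta_0$ when $|x-L\Gamma(j')|\le L_0+1$. After a translation, $u_\xi(\tau,\cdot)$ therefore lies between two fixed continuous initial conditions to which Assumption A applies. By the comparison principle there is a multiple $T$ of $\tau$, independent of $\xi$ and $\vep$, such that
\[
|u_\xi(t,x)-\rho|\le\eta/4\qquad\text{for }t\ge T,\ |x-L\Gamma(j')|\le7L.
\]
By \eqref{Gamma} this region covers block $j$. Using Lemma \ref{dual}(b), choose $R$ so that the dual from a site of block $j$ leaves $\Lambda_j$ within time $2T$ with probability at most $\eta/8$.

For $y$ in block $j$, let $\chi_y$ be the indicator that the dual from $(y,t)$ leaves $\Lambda_j$. Let $\chi'_y$ be the indicator that it stays in $\Lambda_j$ and touches $X$, and let $U_y=(1-\chi_y)\xi_t(y)$. These variables are determined by the events in $\Lambda_j\times[0,t]$, and
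\[
|\zeta_t(y)-U_y|\le\chi_y+\chi_y'.
\]
We have $E\chi_y\le\eta/8$, and $|EU_y-\rho|\le3\eta/8+o(1)$ by Lemma \ref{hydro}. A cube has about $(a/\vep)^d$ sites. By Lemma \ref{dual}(c), the averages of $U$ and of $\chi$ over a cube have variance $O(\vep^{d-2})$. By Lemma \ref{touch}, the average of $\chi'$ has mean $O(\vep^{d-5/2})$. The number of cubes in a block does not depend on $\vep$. So with probability tending to one, uniformly in the data,
\[
|\operatorname{avg}U-\rho|+\operatorname{avg}\chi+\operatorname{avg}\chi'\le\eta
\]
in every cube of block $j$. This is the required set. With no mark, take $\chi'=0$.
\end{proof}

\section{Percolation results}\label{perc}

Let $\cL=\{(i,n)\in\Z^2:i+n\text{ is even}\}$. We call its elements {\it vertices}. The vertex $(i,n)$ has {\it level} $n$, {\it children} $(i\pm1,n+1)$ and {\it parents} $(i\pm1,n-1)$. In a {\it $\delta$-field} the vertices are independently closed with probability $\delta$, and otherwise open. An {\it open path} is a sequence of open vertices, each a child of the one before. For a finite set $A$ of vertices on one level, let $\hgt(A)$ be the supremum of the number of vertices in an open path starting in $A$. It is $0$ if all of $A$ is closed. By reflection, the next lemma also holds for paths followed downward.

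\begin{lem}\label{contour}
Let $\gamma\in(0,1)$. If $\delta$ is small enough, then in a $\delta$-field, with $o=(0,0)$:

(a) $P(\hgt(o)=r)\le\gamma^{r+1}$ for every integer $r\ge0$.

(b) $P(\hgt(A)<\infty)\le\gamma^{|A|}$.

(c) With probability at most $\gamma^n$, $\hgt(o)=\infty$ but no open path joins $o$ to a vertex $(i,n)$ with $i\ge n/2$.
\end{lem}

\begin{proof}
Surround each vertex $(i,n)$ by the diamond $\{(x,y):|x-i|+|y-n|\le1\}$. For a finite set $C$ of vertices, orient the boundary sides of the union of their diamonds so that $C$ lies on the left. The boundary splits into closed trails with no side in common. A side is traversed leftward exactly when it separates a vertex of $C$ from a child outside $C$. Half the sides of a closed trail are leftward.

For (b), let $C$ consist of $A$ and all children of vertices on open paths from $A$. If $\hgt(A)<\infty$, then $C$ is finite, and the vertex below each leftward side is closed. The lower right side of each vertex of $A$ is a boundary side. Keep the trails that contain these sides, and let $\ell\ge|A|$ be their total length. They determine at least $\ell/4$ closed vertices. There are at most $4^\ell$ possible collections of trails. Indeed, after each side a trail either continues in one of three ways or ends, and we start each trail at the first unused lower right side of $A$. So the probability in (b) is at most $\sum_{\ell\ge|A|}(4\delta^{1/4})^\ell$.

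For (a), take $A=\{o\}$. The set $C$ is connected and reaches level $r$. Its outer boundary is a closed trail through the lower right side of $o$, of length at least $r+1$. The probability is at most $\sum_{\ell\ge r+1}(3\delta^{1/4})^\ell$.

For (c), let $C$ be the set of vertices of level at most $n$ on open paths from $o$. Follow its outer boundary from the point $(0,-1)$, and stop just before the first side that reaches height $n+1$. We stop at a point $(i+1,n)$ with $(i,n)\in C$, after $\ell\ge n+1$ sides. Since $i<n/2$, the horizontal displacement is at most $\ell/2$, so at least $\ell/4$ of these sides are leftward. Each of them lies below a closed vertex, and so there are at least $\ell/8$ closed vertices. The probability is at most $\sum_{\ell>n}(3\delta^{1/8})^\ell$.
\end{proof}

We now compare the particle system with a $\delta$-field. Let $t_0=0$, $t_1\in[T,2T]$ and $t_n=t_1+(n-1)T$. On each level, the vertex $(i,n)$ represents block $\lfloor i/2\rfloor$; this is a bijection between the level and $\Z$. For $n\ge0$ call the vertex {\it good} if its block is good at time $t_n$. For $n\ge1$ call it {\it overloaded} if the mark makes more than $\vep^{-5/2}$ jumps from sites of $\Lambda_{\lfloor i/2\rfloor}$ during $(t_{n-1},t_n]$. For the unmarked process no vertex is overloaded.

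\begin{lem}\label{compare}
Let $\delta>0$. For small $\vep$, the process can be coupled with a $\delta$-field, independent of the initial state and of the path of the mark, so that the following holds. Every open vertex of level $n\ge1$ that is not overloaded and has a good parent is good.
\end{lem}

\begin{proof}
Condition on the path of the mark and on everything constructed up to time $t_{n-1}$. To each vertex of level $n$ that has a good parent and is not overloaded, attach the indicator of the set given by Lemma \ref{block}. To the other vertices of level $n$ attach the value $1$. Indexed by $\Z^d$ through $\Gamma$, these variables have range of dependence at most $2R/L$, and each has mean at least $1-\delta_0$.

Liggett, Schonmann and Stacey \cite{LSS} proved that such a field dominates product measure with density $1-\delta$, provided $\delta_0$ is small in terms of $\delta$, $d$ and the range. Use the resulting coupling to define level $n$ of the $\delta$-field, and continue by induction. Choose the levels $n\le0$ independently.
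\end{proof}

\begin{lem}\label{spread}
Let $\gamma\in(0,\frac12]$, let $\vep$ be small, and let $A\subset G(\xi_0)$ be finite and nonempty. There is a set $\Omega$ with $P(\Omega)\ge1-\gamma^{|A|}$ on which $G(\xi_{t_N})\ne\emptyset$ for all $N$. Moreover, for all $N$ larger than a constant depending only on $A$, and all sets of integers $B\subset[-N/5,N/5]$,
\[
P(\Omega,\ B\cap G(\xi_{t_N})=\emptyset)\le\gamma^{|B|}+2|A|\gamma^N.
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{compare} with a $\delta$ for which Lemma \ref{contour} holds. Let $\Omega$ be the set on which $\hgt((2j,0))=\infty$ for some $j\in A$. The first assertion follows from Lemma \ref{contour}(b).

By Lemma \ref{contour}(c) and its mirror image, outside a set of probability $2|A|\gamma^N$ every such vertex $(2j,0)$ starts two open paths that end on level $N$, one at a position at least $2j+N/2$ and one at a position at most $2j-N/2$. For large $N$, the vertices of level $N$ that represent $B$ lie between these endpoints. With probability at least $1-\gamma^{|B|}$, one of them is joined to level $0$ by an open path. That path must share a vertex with one of the other two, since paths in $\cL$ cannot cross without meeting. Its endpoint is then joined to $(2j,0)$ by an open path, and so is good.
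\end{proof}

The last lemma of this section controls the blocks visited by the mark. Let $m=T/\tau$. For $n\ge2$ define
\[
\cW_n=\{\vep|X_s|\le n^2\text{ for all }s\le nT\},\qquad N_n=\#\{0\le k<nm:\ j(X_{k\tau})\notin G(\zeta_{k\tau})\}.
\]

\begin{lem}\label{bad}
Given $\theta\in(0,1)$ and $M>0$, there are $\delta\in(0,1)$ and $C$ such that the following holds for small $\vep$ and all $n\ge2$, $\kappa\ge0$. Let $Z_0=(\xi,x)$ with $\xi$ random, and let $\Omega$ be a measurable set such that
\begin{equation}\label{badhyp}
P(\Omega,\ B\cap G(\xi)=\emptyset)\le\delta^{|B|-2^d}+\kappa\quad\text{for all }B\subset[-2n^{2d},2n^{2d}]\text{ with }|B|\le n.
\end{equation}
Run $Z$ under $\bar P$, with the events and the mark independent of $(\xi,\Omega)$. Then
\[
\bar P\bigl(\Omega\cap\cW_n,\ N_n>(\theta n+1)m\bigr)\le C(e^{-Mn}+4^n\kappa).
\]
\end{lem}

\begin{proof}
Choose $\gamma\le\frac14$ with $4(2\gamma)^\theta\le e^{-M}$, and then $\delta$ as in Lemma \ref{contour}.

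\medskip\noindent{\it Step 1. Reduction to a fixed set of vertices.}
The number of jumps of $X$ in $[0,nT]$ is Poisson with mean at most $(\vep^{-2}+c_b)nT$. For small $\vep$ it exceeds $\vep^{-9/4}n$ with probability at most $e^{-Mn}$. So we may condition on a path in $\cW_n$ with at most $\vep^{-9/4}n$ jumps.

If $N_n>(\theta n+1)m$, there are $r\in\{0,\dots,m-1\}$ and $S\subset\{1,\dots,n-1\}$ with $|S|>\theta n$ such that $N_n$ counts $k=lm+r$ for every $l\in S$. There are at most $m2^n$ choices of $(r,S)$. Fix one, and use Lemma \ref{compare} with $t_1=T+r\tau$, conditionally on $(\xi,\Omega)$. Let $v_l$ be the vertex of level $l$ that represents $j(X_{t_l})$. We must bound the probability that $\Omega$ occurs and no $v_l$, $l\in S$, is good. By \eqref{Gamma} and $L\ge4$, we have $|j(X_{t_l})|\le n^{2d}$.

\medskip\noindent{\it Step 2. Removal of the overloaded vertices.}
Let $E$ be the set on which no $v_l$, $l\in S$, is the endpoint of an open path that starts on level $1$ at a child of a good vertex. It depends only on $G(\xi)$ and the field. Let $O$ be the set of overloaded vertices on levels less than $n$. It is deterministic, and $|O|\le(2R/L+1)^d\vep^{1/4}n$. If no $v_l$, $l\in S$, is good, then $E$ holds for the field obtained by closing all vertices of $O$. That field has the law of a $\delta$-field conditioned on $O$ being closed. So the probability in Step 1 is at most
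\begin{equation}\label{overload}
\delta^{-|O|}P(\Omega\cap E)\le2^nP(\Omega\cap E)
\end{equation}
for small $\vep$.

\medskip\noindent{\it Step 3. Exploration from the top.}
Let $l_1=\max S$. Given $l_i$, let $r_i$ be one plus the downward height of $v_{l_i}$, and let $l_{i+1}$ be the largest element of $S$ that is at most $l_i-r_i$. Stop when there is no such element. Let $E'$ be the set on which none of the explored vertices $v_{l_i}$ is joined to level $0$ by an open path. On $E'$ the $r_i$ are finite and the intervals $(l_i-r_i,l_i]$ cover $S$, so $\sum r_i\ge|S|$.

Whether $r_i$ takes a given value $r'$ is decided by the levels in $(l_i-r',l_i]$. For a given sequence of values, these intervals are deterministic and disjoint. By Lemma \ref{contour}(a), and since an integer $\ell$ has $2^{\ell-1}$ compositions,
\[
P(E')\le\sum_{\ell\ge|S|}2^{\ell-1}\gamma^\ell\le(2\gamma)^{|S|}.
\]

Now condition on the field on levels $1$ and higher. This determines the explored vertices. If none of them is joined to level $1$ by an open path, then $E'$ holds. Otherwise only the last one is. Let $B$ be the set of blocks represented by the parents of the level $1$ vertices to which it is joined. Then $|B|\le n$ and $B\subset[-2n^{2d},2n^{2d}]$. The conditional probability of $E'$ is $\delta^{|B|}$, while $E$ requires $B\cap G(\xi)=\emptyset$. By \eqref{badhyp}, in both cases the conditional probability of $\Omega\cap E$ is at most $\kappa$ plus $\delta^{-2^d}$ times that of $E'$. Hence
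\[
P(\Omega\cap E)\le\delta^{-2^d}(2\gamma)^{\theta n}+\kappa.
\]
Combine this with \eqref{overload}, sum over $(r,S)$, and recall the choice of $\gamma$.
\end{proof}

\section{Existence and uniqueness of stationary distributions}\label{stationary}

\subsection{Construction of $\nu_\vep$}

Start the process from product measure with density $\rho$. Let $\nu_\vep$ be a subsequential limit of the time averages of the law of $\xi_t$. It is translation invariant, and it is stationary by \cite[Proposition I.1.8]{L}.

For small $\vep$, $G(\xi_0)$ is almost surely infinite. Every $t\ge T$ is of the form $t_N$ for some $t_1\in[T,2T]$. Apply Lemma \ref{spread} given $\xi_0$, and let $N\to\infty$ and then $|A|\to\infty$. This gives $\limsup_{t}P(B\cap G(\xi_t)=\emptyset)\le\gamma^{|B|}$. The condition $B\cap G=\emptyset$ involves finitely many sites. So for each $\gamma\in(0,\frac12]$ and all small $\vep$,
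\begin{equation}\label{rich}
\nu_\vep(B\cap G=\emptyset)\le\gamma^{|B|}\qquad\text{for all finite }B\subset\Z.
\end{equation}

\subsection{Forgetting the initial state}

Choose $\theta\in(0,1)$ so that $\lambda''=\lambda'-\theta(\lambda'+c_b)>\lambda$. Put $M=(c_b+\lambda')T$, and let $\delta$ be given by Lemma \ref{bad}. Unless stated otherwise we take $\gamma=\delta/2$ in Lemma \ref{spread} and in \eqref{rich}, and $\vep$ is small enough for all the preceding results.

\begin{prop}\label{forget}
For each local $F$ there is a $C=C(F,\vep)$ with the following property. Let $n\ge2$ and $\kappa\ge0$. Suppose a random configuration $\xi$ and a measurable set $\Omega$ satisfy
\[
P(\Omega,\ B\cap G(\xi)=\emptyset)\le\gamma^{|B|}+\kappa\qquad\text{for all }B\subset[-2n^{2d},2n^{2d}].
\]
Then $E[\,|P_{nT}F(\xi)-\nu_\vep(F)|\,;\Omega]\le Ce^{-\lambda nT}+C^n\kappa$.
\end{prop}

\begin{proof}
{\it Step 1. Interpolation.}
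Let $\xi'$ have law $\nu_\vep$ and be independent of $(\xi,\Omega)$. By stationarity it suffices to bound $E[\,|P_{nT}F(\xi)-P_{nT}F(\xi')|\,;\Omega]$. List the sites of $\Z^d$ one cube after another. Let $\xi^{(x)}$ equal $\xi'$ at the sites before $x$, $0$ at $x$, and $\xi$ at the sites after $x$. Put $z_x=(\xi^{(x)},x)$. Since $P_{nT}F$ is continuous, a telescoping sum and Lemma \ref{gradient} give
\begin{equation}\label{telescope}
|P_{nT}F(\xi)-P_{nT}F(\xi')|\le\sum_x|K_{nT}\nabla F(z_x)|.
\end{equation}
A block that is good for both $\xi$ and $\xi'$ is good for $\xi^{(x)}$, unless it is one of the $2^d$ blocks containing $x$. Let $B\subset[-2n^{2d},2n^{2d}]$ with $|B|\le n$, and let $B'$ be $B$ with those blocks removed. By independence and \eqref{rich},
\begin{equation}\label{interp}
P(\Omega,\ B\cap G(\xi^{(x)})=\emptyset)\le\sum_{B_1\subset B'}(\gamma^{|B_1|}+\kappa)\gamma^{|B'\setminus B_1|}\le\delta^{|B|-2^d}+2^n\kappa.
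\end{equation}

\medskip\noindent{\it Step 2. A product of weights.}
By \eqref{fk}, $K_\tau(z,\cdot)$ has a jointly measurable density $w(z,\cdot)$ with respect to $\bar P_z(Z_\tau\in\cdot)$, and $|w|\le e^{c_b\tau}$. By the semigroup property,
\[
|K_{nT}\nabla F(z)|\le\bar E_z\bigl[U_n|\nabla F(Z_{nT})|\bigr],\qquad U_n=\prod_{k=0}^{nm-1}|w(Z_{k\tau},Z_{(k+1)\tau})|\le e^{c_bnT}.
\]
Given the past up to time $k\tau$, the $k$th factor has mean $\|K_\tau(Z_{k\tau},\cdot)\|$. This is at most $e^{c_b\tau}$ if $k$ is counted by $N_n$. Otherwise it is at most $e^{-\lambda'\tau}$, by Lemma \ref{contract}. Successive conditioning gives
\[
\bar E_z\bigl[U_n\exp(\lambda'nT-(\lambda'+c_b)\tau N_n)\bigr]\le1,
\]
and therefore, for every $z$,
\begin{equation}\label{fewbad}
\bar E_z[U_n;\ N_n\le(\theta n+1)m]\le Ce^{-\lambda''nT}.
\end{equation}

\medskip\noindent{\it Step 3. Summation over $x$.}
Consider first the contribution to \eqref{telescope} of paths in $\cW_n$. Only starting points with $\vep|x|\le n^2$ matter, and there are at most $Cn^{2d}$ of them. By \eqref{fewbad}, \eqref{interp} and Lemma \ref{bad}, the expectation of this contribution on $\Omega$ is at most
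\[
Cn^{2d}\bigl[e^{-\lambda''nT}+e^{c_bnT}(e^{-Mn}+8^n\kappa)\bigr].
\]
This has the required form.

For the remaining paths, note that $\nabla F(Z_{nT})=0$ unless $X_{nT}$ lies in the finite set of coordinates on which $F$ depends. The law of $X-X_0$ does not depend on the initial state. So for each such coordinate $y$, \eqref{tail} gives
\[
\sum_x\bar P_{z_x}(X_{nT}=y,\ \cW_n^c)=\bar P\Bigl(\sup_{s\le nT}\vep|y+X_s-X_{nT}|>n^2\Bigr)\le Ce^{Cn-n^2/2}.
\]
After multiplication by $2\|F\|_\infty e^{c_bnT}$ this is still at most $Ce^{-\lambda nT}$.
\end{proof}

\subsection{Creating good blocks}

An irreducibility property similar to the one proved next is used in \cite{CP14}.

\begin{lem}\label{seed}
Let $T_k$ be the first integer time $t$ at which $\xi_t$ is a trap or $|G(\xi_t)|\ge k$. Then $T_k<\infty$ almost surely, for every $k$ and every initial state.
\end{lem}

\begin{proof}
A {\it move} copies the value at a site $y$ to a site $y+e$ with $p(e)>0$. Suppose $\xi(0)\ne\xi(v)$ for a coordinate unit vector $v$. We claim that any pattern $\pi$ on any finite set $\Lambda$ can be produced by a finite sequence of moves that depends only on $v$, $\xi(0)$ and $\pi$.

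A pair of opposite values at $(y,y+v)$ can be carried to $(y+e,y+v+e)$ by two moves, made in the right order if $e=\pm v$. By irreducibility the pair can be carried anywhere. Fix $e$, not parallel to $v$, with $p(e)>0$. Join the points of $\Lambda\cup(\Lambda-v)$ by finitely many paths with steps in the support of $p$. Take $N$ so large that the translates of these paths by $Ne$ and by $Ne+v$ miss $\Lambda$, and carry the pair to a point on the first of these translates.

Now treat the sites $x\in\Lambda$ in increasing order of $x\cdot e$. Carry the pair along the translated paths until its member with value $\pi(x)$ is at $x+Ne$. Then copy this value successively to $x+(N-1)e,\dots,x+e,x$. This alters neither the pair nor any site of $\Lambda$ treated earlier. The claim follows.

With positive probability the prescribed moves occur in order during $[0,1]$, and no other event occurs at the sites involved. Take for $\Lambda$ a box so large that each of its translates contains $k$ blocks. For small $\vep$ there is a configuration in which all blocks are good. Every nonconstant configuration contains a pair as above, and there are finitely many patterns on $\Lambda$. Hence $P_\xi(|G(\xi_1)|\ge k)$ is bounded below over nonconstant $\xi$. A constant configuration that is not a trap is nonconstant at time $1$ with positive probability. So $\inf_\xi P_\xi(T_k\le2)>0$, and the Markov property gives the result.
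\end{proof}

\subsection{Proof of Theorem \ref{main}}

(a) Fix a local $F$ and define
\[
\psi_n(\xi)=|P_{nT}F(\xi)-\nu_\vep(F)|\,1\{\xi\text{ is not a trap}\},\qquad\phi(\xi)=\limsup_{n\to\infty}\ \limsup_{t\to\infty}E_\xi\psi_n(\xi_t).
\]
Then $\phi=0$ at traps. Suppose $|G(\xi)|\ge k$. Apply Lemma \ref{spread} with $|A|=k$ and $t_N=t$, and then Proposition \ref{forget} with $\kappa=2k\gamma^N$. For fixed $n$ and large $t$ this gives
\[
E_\xi\psi_n(\xi_t)\le2\|F\|_\infty\gamma^k+Ce^{-\lambda nT}+2kC^n\gamma^N.
\]
Hence $\phi(\xi)\le2\|F\|_\infty\gamma^k$. For an arbitrary $\xi$, Lemma \ref{seed}, the strong Markov property and Fatou's lemma give
\[
\phi(\xi)\le E_\xi\phi(\xi_{T_k})\le2\|F\|_\infty\gamma^k.
\]
As $k$ is arbitrary, $\phi\equiv0$. Now write $E_\xi F(\xi_{t+nT})=E_\xi P_{nT}F(\xi_t)$, and split according to whether $\xi_t$ is a trap. We obtain
\[
\limsup_{t\to\infty}\bigl|E_\xi F(\xi_t)-\beta_0(\xi)F(\zero)-\beta_1(\xi)F(\one)-\beta_\infty(\xi)\nu_\vep(F)\bigr|\le\phi(\xi)=0,
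\]
which is \eqref{cct}.

Suppose $0<\rho<1$. Then every good block contains both types. By \eqref{rich}, $G$ is infinite $\nu_\vep$-almost surely, so there are infinitely many sites of each type. From a nonconstant state, a good block appears with positive probability, by the proof of Lemma \ref{seed}. On the set $\Omega$ of Lemma \ref{spread} the process is then never absorbed. So $\beta_\infty>0$ at every nonconstant state.

\medskip\noindent
(b) Let $F$ be local. By stationarity, $\nu_\vep(F)=\int P_\tau F\,d\nu_\vep$. By \eqref{rich}, in which $\gamma$ may be taken as small as we like, $\nu_\vep(0\in G)\to1$ as $\vep\to0$. So \eqref{short} and \eqref{smooth} give
\[
\limsup_{\vep\to0}|\nu_\vep(F)-\langle F\rangle_\rho|\le C_F(\tau+\eta)\le2C_F\eta.
\]
Neither $\nu_\vep$ nor $C_F$ depends on $\eta$, which can be taken arbitrarily small.

\medskip\noindent
(c) Apply Proposition \ref{forget} with $\xi$ of law $\nu_\vep$, $\Omega$ the whole space, and $\kappa=0$. This gives the first bound for $t=nT$. It extends to all $t$, since by stationarity the left side is nonincreasing in $t$. For the second bound, write
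\[
\Cov_{\nu_\vep}(F,F'_x)=\int\Cov_\xi(F(\xi_t),F'_x(\xi_t))\,\nu_\vep(d\xi)+\Cov_{\nu_\vep}(P_tF,P_tF'_x).
\]
The last term is at most $Ce^{-\lambda t}$ in absolute value. The integrand is bounded by a constant times the probability that the duals of the two sets of coordinates share a site. By Lemma \ref{dual}(b) this is at most $Ce^{C_2t-\vep|x|/3}$, where $C_2$ depends on none of $\vep$, $F$, $F'$. Take $t=\vep|x|/(6C_2)$. \qed

\section{Extinction of the process}\label{extinction}

\begin{proof}[Proof of Theorem \ref{ext}]
Product measure with density $0$ is the point mass at the trap $\zero$, so $\nu_\vep=\delta_\zero$. Suppose first that $|G(\xi_0)|\ge k$. Let $\Omega$ be given by Lemma \ref{spread}, with $|A|=k$ and $t_N=NT$. Fix a site $x$ and let $F(\xi)=\xi(x)$. Put
\[
n=n(N)=\lfloor N^{1/(3d)}\rfloor,\qquad q_N=P_{nT}F(\xi_{(N-n)T}).
\]
For large $N$ we have $2n^{2d}\le(N-n)/5$. So Lemma \ref{spread} and Proposition \ref{forget} give
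\[
E[q_N;\Omega]\le Ce^{-\lambda nT}+2kC^n\gamma^{N-n},
\]
which tends to $0$ faster than any power of $N$. Since $q_N$ is the conditional probability that $\xi_{NT}(x)=1$ given $\xi_{(N-n)T}$,
\begin{align*}
P(\Omega,\ \xi_{NT}(x)=1)&\le P(\xi_{NT}(x)=1,\ q_N\le N^{-2})+P(\Omega,\ q_N>N^{-2})\\
&\le N^{-2}+N^2E[q_N;\Omega].
\end{align*}
This is summable. So almost surely on $\Omega$, $\xi_{NT}(x)=0$ for all large $N$.

From any stopping time at which $x$ is in state $1$, it stays in that state for a further time $T$ with conditional probability at least $e^{-(\vep^{-2}+c^*)T}$. By the conditional Borel--Cantelli lemma, if $\xi_t(x)=1$ at arbitrarily large times, then almost surely $\xi_{NT}(x)=1$ for infinitely many $N$. Hence, almost surely on $\Omega$, every site is eventually $0$. Recall that $P(\Omega)\ge1-\gamma^k$.

For a general initial state, apply this at the time $T_k$ of Lemma \ref{seed}. With probability at least $1-\gamma^k$, either the process is absorbed in $\one$ or every site is eventually $0$. Let $k\to\infty$. If there are initially infinitely many $0$'s, then absorption in $\one$ has probability zero, and so the $0$'s take over.
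\end{proof}

\end{document}
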